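\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\eps{\epsilon}
\def\ev#1{{\cal #1}}
\def\KK{\mathfrak{K}}
\DeclareMathOperator{\Lim}{Lim}

\title{Exact Brownian non-intersection probabilities\\ in an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the probability that $n$ independent planar Brownian paths crossing the annulus $\{r<|z|<1\}$ are disjoint, for every $n$ and every $r$. The answer is an explicit series whose leading power is the intersection exponent of Lawler, Schramm and Werner. For two paths it begins
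$$
\frac{8\sqrt3}{\pi^2}\,\log^2(1/r)\; r^{5/4}\,\bigl(1+3r^{5/3}+r^2+\cdots\bigr).
$$
We also prove Cardy's 2002 formula for the distribution of the number of critical percolation clusters that cross an annulus.

The Brownian probabilities are shown to be, up to explicit factors, the factorial moments of this number. Their generating function is then identified with a theta function by means of a discrete holomorphic observable. The known formula for one path fixes the normalization.
\end{abstract}

\tableofcontents

\section{Introduction}

Lawler, Schramm and Werner \cite{LSW2} proved that $n\ge2$ independent planar Brownian motions, started from distinct points, remain disjoint up to time $t$ with probability $t^{-\zeta_n+o(1)}$, where
$$
\zeta_n=\frac{4n^2-1}{24}\,,
$$
as predicted by Duplantier and Kwon \cite{DK}. In this paper we determine the non-intersection probability itself, in the conformally invariant form of the problem.

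Let $B^1,\dots,B^n$ be independent planar Brownian motions started at $0$, and let $r\in(0,1)$. Stop each of them on the unit circle, and keep only the part of the path after its last visit to $\{|z|=r\}$. For $n\ge2$, let $p_n(r)$ be the probability that these $n$ crossings of the annulus are pairwise disjoint. Let $p_1(r)$ be the probability that a single crossing does not separate the two circles. It is well known that $p_n(r)=r^{2\zeta_n+o(1)}$ as $r\to0$ for $n\ge 2$; see \cite{LW,LSW2,LSWsharp}.

Let $T_k$ be the Chebyshev polynomial defined by $T_k(\cos\phi)=\cos k\phi$, and let $T_k^{(n)}$ be its $n$-th derivative.

\begin{theorem}\label{main}
For all $n\ge1$ and all $r\in(0,1)$,
$$
p_n(r)=\frac{2}{\sqrt3}\left(\frac{\sqrt3\,\log(1/r)}{\pi}\right)^{n}
\frac{\sum_{k\ge n}T_k^{(n)}(1/2)\; r^{(4k^2-1)/12}}{\prod_{j\ge1}(1-r^{2j})}\,.
$$
\end{theorem}

Since $T_n^{(n)}=2^{n-1}n!$ and $T_{n+1}^{(n)}(1/2)=2^{n-1}(n+1)!$, we can read off the leading constant and the exact order of the correction.

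\begin{corollary}
For $n\ge2$, as $r\to0$,
$$
p_n(r)=\frac{n!}{\sqrt3}\left(\frac{2\sqrt3\,\log(1/r)}{\pi}\right)^{n} r^{2\zeta_n}
\Bigl(1+(n+1)\,r^{(2n+1)/3}+r^2+O(r^{11/3})\Bigr).
$$
\end{corollary}

Earlier refinements of the exponents give estimates up to constants \cite{Lcut,LSWsharp}, or convergence with constants and rates that are not explicit \cite{L95,LSWan}. The case $n=1$ of Theorem \ref{main} is due to Cai, Fu, Sun and Xie \cite{CFSX}, who used Liouville quantum gravity and proposed the case of several paths as a further problem. Their result is an input to our proof.

The proof goes through critical site percolation on the triangular lattice of mesh $\delta$, on a cylinder of circumference $2\pi$ and height $L=\log(1/r)$. Let $N$ be the number of black clusters that join the two boundary circles and do not wind around the cylinder. Write $(N)_n=N(N-1)\cdots(N-n+1)$.

\begin{theorem}\label{moments}
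For all $n\ge1$,
$$
\lim_{\delta\to0}\E\bigl[(N)_n\bigr]=\Bigl(\frac{\sqrt3\,\pi}{2L}\Bigr)^{n}p_n(r).
$$
\end{theorem}

\begin{theorem}\label{cardy}
Let $a_{k,n}$ be the coefficient of $y^{2n}$ in $T_{2k}(y)$. For all $n\ge1$,
$$
\lim_{\delta\to0}\P[N=n]=\frac{3^{\,n-1/2}}{2^{2n-1}}\;
\frac{\sum_{k\ge n}a_{k,n}\,r^{(4k^2-1)/12}}{\prod_{j\ge1}(1-r^{2j})}\,.
$$
\end{theorem}

Theorem \ref{cardy} was predicted by Cardy \cite{Ca} with the Coulomb gas method. Sun, Xu and Zhuang \cite{SXZ} proved the resulting formula for $\P[N\ge1]$, and left the other cases open. See also \cite{MW} for an approach to exact formulas for conformal loop ensembles through SLE martingales.

Let us say what is not done here. We do not compute a constant for the problem with a fixed time $t$, and we do not treat the exponents $\zeta(n,\lambda)$ for packs of paths. Our argument determines all the ratios $p_n/p_1$, but it takes $p_1$ from \cite{CFSX}. It is therefore not an independent derivation of $\zeta_n$.

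Several ideas are borrowed. The link between percolation hulls and Brownian excursions comes from conformal restriction \cite{LW,LSWres}, and the expected number of crossings of a quadrilateral was found in \cite{HS}. Our observable is a weighted version of Smirnov's \cite{Sm}, in the loop formulation of Khristoforov and Smirnov \cite{KS}. Its weights are suggested by Cardy's calculation \cite{Ca}.

After some preliminaries, we prove Theorem \ref{moments} in Section \ref{S.exc}. In Section \ref{S.obs} we construct the observable, and show that its scaling limit is a theta function up to an explicit factor and an unknown multiplier. In Section \ref{S.det} the multiplier is determined by expanding the observable at a boundary point.

\section{Preliminaries}

\subsection{Notation}

Throughout, $r=e^{-L}$ is fixed, $S$ is the strip $\R\times[0,L]\subset\mathbb C$, and $\ev C=S/2\pi\Z$ is the cylinder. Their boundary components are called the \textbf{bottom} and the \textbf{top}. The disc $D(z,\rho)$ and the annulus $A(z;s,\rho)=D(z,\rho)\setminus D(z,s)$ are always intersected with $S$ or $\ev C$. We set $\rho_0=\min(L,1)/100$. The positive constants $C$ and $\alpha$ may depend on $L$ and may change from line to line.

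A \textbf{corridor} is the region of $S$ between two disjoint simple polygonal paths from the bottom to the top. The \textbf{cross-ratio} of two disjoint boundary arcs of a simply connected domain is the number $x\in(0,1)$ such that a conformal map onto the upper half-plane $\HH$ sends them to $[0,x]$ and $[1,\infty]$.

\subsection{The excursion measure}

We normalize the Brownian excursion measure in $\HH$ so that the endpoints have density $\frac{\sqrt3}{4\pi}(x-y)^{-2}\,dx\,dy$. This measure is conformally invariant and has the restriction property \cite{LW,Lbook}. The excursions from one boundary arc to another have mass $-\frac{\sqrt3}{4\pi}\log(1-x)$, where $x$ is the cross-ratio.

Let $\mu$ be the excursion measure in $S$, restricted to paths from the bottom to the top that start in $[0,2\pi)$. Its mass is $\sqrt3\,\pi/(2L)$. Under $z\mapsto re^{-iz}$, the normalized measure becomes the law of the annulus crossing described in the introduction.

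For compact sets $K_1,\dots,K_n\subset S$, let $\Delta$ be the least distance between two members of the family $(K_i+2\pi k)_{i\le n,\,k\in\Z}$. Then
\begin{equation}\label{fn}
f_n:=\mu^{\otimes n}[\Delta>0]=\Bigl(\frac{\sqrt3\,\pi}{2L}\Bigr)^{n}p_n(r).
\end{equation}
Indeed, a path does not separate the two circles exactly when its lifts are disjoint, and for $n\geq 2$ this is automatic if the paths avoid each other. We put $f_0=1$.

\subsection{Percolation on the cylinder}

Tile the plane with regular hexagons of width $\delta$ that have two vertical sides. We take $2\pi/\delta$ to be an integer, and let the bottom and the top pass through the centers of two rows. Rounding to the lattice will not be mentioned. The vertical edges cut by the boundary are called \textbf{legs}.

Under $\P$, the hexagons of $\ev C$ are independently black or white with probability $1/2$. The edges between different colors form disjoint simple curves, which we call \textbf{lines}. A line is of one of three kinds.
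\begin{itemize}
\item A \textbf{loop} is contractible or winds around $\ev C$. Let $\Lambda$ be the number of winding loops.
\item An \textbf{arc} has both ends on the same boundary circle. It cuts off a disc from $\ev C$, and is said to \textbf{cover} the points of that disc.
\item A \textbf{crossing} goes from the bottom to the top. It is \textbf{positive} if black lies on its left. Let $M$ be the number of crossings.
\end{itemize}
Positive and negative crossings alternate, and there are $N$ of each, so $M=2N$.

An \textbf{arm} is a monochromatic path across an annulus, and a \textbf{strand} is a piece of a line across an annulus. We use the BK inequality and the following standard estimates \cite{No,We}, valid as $\delta\to0$ with $s<\rho$ fixed.
\begin{enumerate}
\item[(i)] An arm across $A(z;s,\rho)$ has probability at most $C(s/\rho)^\alpha$. Six arms of alternating colors have probability at most $C(s/\rho)^{2+\alpha}$.
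\item[(ii)] If $z$ is on the boundary and $j\in\{1,2,3\}$, then $j$ arms of alternating colors have probability at most $C(s/\rho)^{j(j+1)/6}$.
\end{enumerate}
We also use two crossing formulas, for a polygon or a half-disc with two boundary arcs of cross-ratio $x$.
\begin{enumerate}
\item[(iii)] (Cardy's formula \cite{Sm}.) The probability that a black path joins the arcs tends to
$$G(x)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\int_0^x\bigl(y(1-y)\bigr)^{-2/3}dy.$$
Thus $G(x)\sim c_0x^{1/3}$ as $x\to0$, for a constant $c_0>0$.
\item[(iv)] (Watts' formula \cite{Du,SW}.) The probability that a black path and a white path both join the arcs tends to
$$\frac{\sqrt3}{2\pi}\,x\;{}_3F_2(1,1,4/3;\,2,5/3;\,x)=\frac{\sqrt3}{2\pi}\,x+O(x^2).$$
\end{enumerate}

Two variants of $\P$ will be needed. Let $I=[-\eps,0]$, where $0<\eps<\rho_0$. Under $\P^I$, the bottom hexagons along $I$ are black and are merged into one \textbf{wired face}. The lines then form a uniformly chosen set of edges that has even degree at every vertex, uses no leg in $I$, and uses an even number of top legs.

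Next let $z$ be the midpoint of an edge that is not a leg. The measure $\P^z$ is uniform on the configurations with the same three properties in which exactly one half of this edge is present. So one line joins $z$ to the boundary. It is not counted as an arc or a crossing.

Taking the symmetric difference with a fixed lattice path from $z$ to a bottom leg outside $I$ maps $\P^z$ to $\P^I$. Hence under $\P^z$ the lines are still a local function of independent colors. In a simply connected region that avoids $z$, they are ordinary percolation lines, after the colors of a deterministic set of hexagons have been reversed.

\subsection{A moment bound}

\begin{lemma}\label{tail}
Under each of $\P$, $\P^I$ and $\P^z$, there is a random variable $X\ge M+\Lambda$ that does not depend on the colors in $D(0,2\rho_0)$, such that for every $\lambda>1$ the expectation of $\lambda^X$ stays bounded as $\delta\to0$, uniformly in $\eps$ and $z$.
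\end{lemma}

\begin{proof}
Let $Y$ be the number of strands across $A(y;\rho,2\rho)$, where $\rho\le\rho_0$ and $D(y,3\rho)$ avoids $z$ and $I$. There are at least $Y/2-1$ disjoint black arms across this annulus. Cover its middle circle by $m$ discs of radius $s\rho$, where $m$ depends only on $s$. By (i) and the BK inequality, the probability of $j$ disjoint black arms is at most $(j+1)^m(Cs^\alpha)^j$. Since $s$ is arbitrary,
\begin{equation}\label{strands}
\limsup_{\delta\to0}\E[\lambda^Y]\le C_\lambda\qquad\text{for all }\lambda>1,
\end{equation}
with $C_\lambda$ independent of $y$ and $\rho$.

A crossing or a winding loop has diameter at least $100\rho_0$, so it has a point at distance at least $10\rho_0$ from both $0$ and $z$. It therefore contains a strand across $A(y;\rho_0,2\rho_0)$, for some $y$ in a fixed $\rho_0$-net at distance at least $9\rho_0$ from $0$ and $z$. Let $X$ be the total number of such strands, and apply H\"older's inequality.
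\end{proof}

\section{Percolation lines and Brownian excursions}\label{S.exc}

\subsection{One line}

The \textbf{hull} of a lattice path is the union of the hexagons adjacent to its edges. Consider percolation in $S$, without periodicity. Let $\mu_\delta$ give to each simple lattice path from a leg in $[0,2\pi)$ to a top leg the probability that it is a positive crossing. This probability is $2^{-h}$, where $h$ is the number of hexagons in the hull.

We regard $\mu_\delta$ as a measure on pairs $(y,K)$, where $y$ is the starting point and $K$ is the hull, and we use the Hausdorff metric for $K$. By \eqref{strands} and the Russo--Seymour--Welsh estimates, these measures have bounded mass and are tight. The \textbf{filling} of $K$ is the complement of the two unbounded components of $S\setminus K$.

\begin{lemma}\label{one}
Under any subsequential limit $\mu'$ of $\mu_\delta$, the starting point and the filling have the same joint law as under $\mu$.
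\end{lemma}

\begin{proof}
Let $O$ be a corridor, and let $J\subset[0,2\pi)$ be a compact interval inside its bottom side. Cut $J$ into intervals $J'$ of length $s$. Let $Q$ be the number of crossings of either sign that start in $J'$ and have their hull in $O$. Let $x=O(s)$ be the cross-ratio of $J'$ and the top side of $O$.

We have $Q\ge1$ exactly when a black path and a white path both join $J'$ to the top in $O$. By (iv), this has limiting probability $\frac{\sqrt3}{2\pi}x+O(s^2)$. If $Q\ge2$, there are three alternating arms from distance $3s$ to distance $\rho_0$ of $J'$. Moreover, $Q$ is at most the number of strands from distance $s$ to distance $2s$, which is independent of these arms. By (ii) and \eqref{strands}, $\E[Q;\,Q\ge2]=O(s^2)$.

By symmetry of the colors, the positive crossings contribute half of $\E[Q]$, that is, $\frac{\sqrt3}{4\pi}x+O(s^2)$. Up to $O(s^2)$, this is the $\mu$-mass of the excursions from $J'$ that stay in $O$. Summing over $J'$ and letting $s\to0$ gives
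$$
\mu_\delta[y\in J,\ K\subset O]\longrightarrow\mu[y\in J,\ K\subset O].
$$
The right-hand side is continuous under small changes of $J$ and $O$. So $\mu'$ and $\mu$ agree on the events that $y\in J$ and $K$ lies in the relative interior of $O$. These events are stable under intersection, and they generate the $\sigma$-field of the starting point and the filling (compare \cite[Section 3]{LSWres}).
\end{proof}

\subsection{Several lines}

We first check that disjoint hulls do not touch in the limit. Lift the configuration from $\ev C$ to $S$. Let $\ev B_s$ be the event that some disc of radius $s$ meets two crossings, and also meets either $\partial S$ or a third line that reaches $\partial S$.

\begin{lemma}\label{touch}
Under $\P$, and under $\P^I$ with $\eps$ fixed, the probability of $\ev B_s$ tends to $0$ when $\delta\to0$ and then $s\to0$.
\end{lemma}

\begin{proof}
Let $s\ll\rho\ll\rho'$. If the disc is at distance at least $\rho$ from $\partial S$, then the three lines give six strands, and so six alternating arms, out to distance $\rho$. By (i) and a union bound, this has probability $O(s^{-2}(s/\rho)^{2+\alpha})$.

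Otherwise two crossings meet $D(x,2\rho)$ for some boundary point $x$. If $x$ is at distance at least $\rho'$ from the endpoints of $I$, there are three alternating arms across $A(x;2\rho,\rho')$. (For $x\in I$ each crossing gives two strands, so these arms can be chosen to avoid the wired face.) By (ii) and a union bound, this has probability $O(\rho^{-1}(\rho/\rho')^2)$. In the remaining case there is a white arm from distance $2\rho'$ to distance $\rho_0$ of an endpoint of $I$. Now let $s$, $\rho$ and $\rho'$ tend to $0$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
In $S$, two distinct positive crossings are separated by a negative one, so their hulls have no hexagon in common. Conversely, take $n$ paths such that their hulls and all the translates of these by $2\pi\Z$ have no hexagon in common. By independence, the probability that they are all positive crossings of $\ev C$ is the product of their $\mu_\delta$-masses. Thus $\E[(N)_n]$ is exactly the $\mu_\delta^{\otimes n}$-mass of such $n$-tuples.

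If two positive crossings have hulls within distance $s$, then the negative crossing between them shows that $\ev B_{2s}$ holds. Hence
\begin{equation}\label{sandwich}
\mu_\delta^{\otimes n}[\Delta>s]\le\E[(N)_n]\le\mu_\delta^{\otimes n}[\Delta>s]+\E[N^n;\,\ev B_{2s}].
\end{equation}
The last term tends to $0$ when $\delta\to0$ and then $s\to0$, by Lemmas \ref{tail} and \ref{touch}. As $\Delta$ is continuous, $\E[(N)_n]\to(\mu')^{\otimes n}[\Delta>0]$ along any subsequence on which $\mu_\delta\to\mu'$. The event $\{\Delta>0\}$ depends only on the fillings. By Lemma \ref{one} and \eqref{fn}, the limit is $f_n$.
\end{proof}

\subsection{A line next to the wired face}\label{s.wired}

We now work under $\P^I$, with $2\eps<\theta<\rho_0/2$. Let $V$ be the black cluster of the wired face. Let $\ev A$ be the event that $V$ is bordered by a positive crossing that starts in $(0,\theta)$. Let $N'$ be the number of positive crossings that start outside $(0,\theta)$.

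On $\ev A$ there is one arm across $A(0;2\eps,\theta)$, and there are two arms of different colors across $A(0;2\theta,\rho_0)$. These two events and $X$ are independent, so
\begin{equation}\label{Abound}
\limsup_{\delta\to0}\E^I[\lambda^X;\,\ev A]\le C_\lambda\,\eps^{1/3}\theta^{2/3}.
\end{equation}
We write $\Lim$ for the iterated limit $\lim_{\theta\to0}\lim_{\eps\to0}\lim_{\delta\to0}$, taken along subsequences when necessary.

\begin{lemma}\label{palm}
For all $n\ge1$,
$$
\Lim\ \eps^{-1/3}\theta^{-2/3}\,\E^I\bigl[(N')_n;\,\ev A\bigr]=\frac{2c_0}{3\sqrt3}\,f_{n+1}.
$$
\end{lemma}

\begin{proof}
Follow the boundary of $V$ counterclockwise from $0$, and stop on reaching the top or a bottom point outside $[-\eps,\theta]$. The event $\ev A$ says that this walk reaches the top. Let $\KK$ consist of the wired face and the hull of the walk. Let $\nu_\delta$ be the law of $\KK$ for percolation in $S$, restricted to the event that the top is reached.

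On $\ev A$, a negative crossing separates the walk from every other positive crossing. As in the previous proof, it follows that $\E^I[(N')_n;\ev A]$ is the $\nu_\delta\otimes\mu_\delta^{\otimes n}$-mass of the tuples $(\KK,K_1,\dots,K_n)$ whose translates have no hexagon in common, and for which the $K_i$ start outside $[-\eps,\theta]+2\pi\Z$. If two of these translates are within distance $s$, then $\ev B_{2s}$ holds. So the analogue of \eqref{sandwich} is valid. Along a subsequence on which $\nu_\delta\to\nu$, we get
\begin{equation}\label{integral}
\lim_{\delta\to0}\E^I\bigl[(N')_n;\,\ev A\bigr]=\int\nu[\KK\subset O]\,d\mu^{\otimes n}.
\end{equation}
The integral is over the tuples with $\Delta>0$ that start outside $[-\eps,\theta]+2\pi\Z$, and $O$ is the component containing $0$ of the complement of all their translates. Since $n\ge1$, a set contained in $O$ is disjoint from its own translates.

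Let $\varphi:O\to\HH$ be the conformal map with $\varphi(0)=0$ and $\varphi'(0)=1$ that sends the top side of $O$ to an interval $(w,\infty)$. We claim that
\begin{equation}\label{diff}
\nu[\KK\subset O]=G(x)-G\Bigl(x\bigl(1-\varphi(\theta)/w\bigr)\Bigr),
\qquad x=\frac{|\varphi(-\eps)|}{\varphi(\theta)+|\varphi(-\eps)|}\,.
\end{equation}
Suppose first that $O$ is a corridor. The walk leaves $O$ through the top side exactly when $I$ is joined in $O$ by a black path to $\varphi^{-1}[\varphi(\theta),\infty]$, but not to $\varphi^{-1}[\varphi(\theta),w]$. So \eqref{diff} follows from (iii), as in \cite[Lemma 4.3]{LSW2}. The general case follows by exhausting $O$ with corridors.

By \eqref{diff}, $\eps^{-1/3}\theta^{-2/3}\nu[\KK\subset O]$ tends to $c_0/(3w)$ when $\eps\to0$ and then $\theta\to0$. It is bounded, by \eqref{Abound}, so we may pass to the limit in \eqref{integral}.

Finally, the excursions that cross $O$ from the bottom to the top have starting density
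$$\frac{\sqrt3}{4\pi}\int_w^\infty\frac{dy}{y^2}=\frac{\sqrt3}{4\pi w}$$
at $0$. By rotational invariance, the integral of this density with respect to $\mu^{\otimes n}$ over $\{\Delta>0\}$ is $f_{n+1}/(2\pi)$. The limit in the lemma is therefore $\frac{c_0}{3}\cdot\frac{4\pi}{\sqrt3}\cdot\frac{f_{n+1}}{2\pi}$.
\end{proof}

\section{A holomorphic observable}\label{S.obs}

\subsection{Definition and statement}

Let $\chi\in\R$, and set
$$
\beta=\frac\pi3,\qquad u(\chi)=\frac{\cos\chi}{\cos(\pi/6)},\qquad
\Theta(\chi)=\sum_{k\in\Z}r^{k^2/3}e^{2ik\chi}.
$$
The function $\Theta$ is even. It is positive on $\R$, by Poisson summation. We say that a bottom point $x$ of $S$ lies in \textbf{period} $m$ if $2\pi m<x<2\pi(m+1)$.

Let $z\in S$ be the midpoint of an edge, and sample a configuration from $\P^z$, where $z$ is projected to $\ev C$. We give each line a weight.
\begin{itemize}
\item Lift the line that ends at $z$ so that it ends at $z\in S$. Its weight is $e^{i(\chi+m\beta)}$ if its other end is on the bottom in period $m$, and $e^{-i\pi/6}$ if its other end is on the top.
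\item A crossing has weight $u(\chi+m\beta)$, where $m$ is the period in which its first lift to the right of $z$ starts.
\item An arc has weight $0$ if it covers $I$ but not $z$, and weight $1$ otherwise.
\item A loop has weight $2$ if it winds around $\ev C$ above $z$, and weight $1$ otherwise.
\end{itemize}
Let $W$ be the product of the weights, so that $|W|\le2^X$. Define
$$\Phi_\chi(z)=\E^z[W].$$
Then
\begin{equation}\label{shift}
\Phi_\chi(z+2\pi)=\Phi_{\chi+\beta}(z),\qquad\Phi_{\chi+\pi}(z)=-\Phi_\chi(z).
\end{equation}
The second identity holds because $M$ is even when the line from $z$ ends on the bottom, and odd when it ends on the top.

There is a corresponding weight for a boundary point $\theta\in(0,2\pi-\eps)$, under $\P^I$. Let $M_1$ be the number of crossings that start in $(0,\theta)$, and let $M_2=M-M_1$. Let $\ev E$ be the event that every arc covering $I$ also covers $\theta$. Put
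$$
W_\chi(\theta)=1_{\ev E}\;2^\Lambda\;u(\chi+\beta)^{M_1}\,u(\chi)^{M_2}.
$$

Finally, using principal branches, define on $S$
$$
g(z)=c\,e^{i(\pi-z)/6}\prod_{j\ge1}\bigl(1-r^{2j-2}e^{iz}\bigr)^{1/3}\bigl(1-r^{2j}e^{-iz}\bigr)^{1/3},
$$
where $c>0$ is chosen so that $g(\theta)\sim\theta^{1/3}$ as $\theta\searrow0$. This function is positive on $(0,2\pi)$, and for $x\in\R$,
\begin{equation}\label{gprop}
g(z+2\pi)=e^{-i\beta}g(z),\qquad g(x+iL)\in e^{i(\pi-x)/6}\,\R .
\end{equation}

\begin{proposition}\label{limit}
Fix $\chi_0\in\R$. Given any sequence of meshes tending to $0$, one can choose a subsequence and a sequence $\eps\to0$ such that for all $\chi\in\pm\chi_0+\beta\Z$ and all $\theta\in(0,2\pi)$,
$$
F_\chi(\theta):=\lim_{\eps\to0}\lim_{\delta\to0}\eps^{-1/3}\,\E^I[W_\chi(\theta)]
=m_\chi\,\frac{\Theta(\chi+\theta/6)}{g(\theta)}\,,
$$
where the $m_\chi$ are real numbers with $m_{\chi+\beta}=m_\chi$.
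\end{proposition}

The proof has three steps: an exact local relation, a continuity estimate, and the solution of a boundary value problem.

\subsection{The local relation}

\begin{lemma}\label{holo}
Let $v$ be a vertex that is not on a leg. Let $z_1,z_2,z_3$ be the midpoints of its edges, in counterclockwise order, and let $\tau=e^{2\pi i/3}$. Then
$$\Phi_\chi(z_1)+\tau\,\Phi_\chi(z_2)+\tau^2\,\Phi_\chi(z_3)=0.$$
\end{lemma}

\begin{proof}
Fix the configuration outside the three half-edges at $v$, in such a way that one or three lines arrive at the points $z_j$. For each $j$, there is exactly one way to complete it to a configuration of $\P^{z_j}$, and every such configuration arises once. The three completions have the same probability. A line that meets none of the $z_j$ has the same weight in all three. Let $W_j$ be the product of the other weights in the $j$-th completion. It is enough to show that
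\begin{equation}\label{triple}
W_1+\tau W_2+\tau^2W_3=0 .
\end{equation}
This is clear when the $W_j$ are equal, which is the case if only one line arrives. The relation is also unaffected by cyclic relabeling.

Suppose that three lines $\gamma_1,\gamma_2,\gamma_3$ arrive, lifted to end at $z_1,z_2,z_3$. In the $j$-th completion, $\gamma_j$ ends at $z_j$ and the other two are joined at $v$.

Assume first that all three come from the boundary. If they all come from the top, the $W_j$ are equal. Otherwise, label them so that $\gamma_1$ has the leftmost bottom end, and let this end be in period $m$. Put $\phi=\chi+m\beta$. The bottom ends lie in an interval of length less than $2\pi$, since the curves are disjoint in $\ev C$. The table lists the periods of the three ends, or ``top'', and the resulting weights.
$$
\begin{array}{ccc|ccc}
\gamma_1&\gamma_2&\gamma_3&W_1&W_2&W_3\\ \hline
m&m&m&e^{i\phi}&e^{i\phi}&e^{i\phi}\\
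m&m+1&m+1&e^{i\phi}&e^{i(\phi+\beta)}&0\\
m&m&m+1&0&e^{i\phi}&e^{i(\phi+\beta)}\\
m&m+1&\text{top}&e^{i\phi}u(\phi+\beta)&e^{i(\phi+\beta)}u(\phi+\beta)&0\\
m&m&\text{top}&e^{i\phi}u(\phi)&e^{i\phi}u(\phi+\beta)&e^{-i\pi/6}\\
m&\text{top}&\text{top}&e^{i\phi}&e^{-i\pi/6}u(\phi+\beta)&e^{-i\pi/6}u(\phi)
\end{array}
$$
In the second, third and fourth rows, \eqref{triple} follows from $\tau e^{i\beta}=-1$. In the last two rows it follows, respectively, from
$$
u(\phi)+\tau u(\phi+\beta)=e^{i\pi/6-i\phi},\qquad
\tau u(\phi+\beta)+\tau^2u(\phi)=-e^{i\pi/6+i\phi}.
$$
Both identities are checked by writing $u(\phi)=(e^{i\phi}+e^{-i\phi})/\sqrt3$.

Assume now that $\gamma_2$ and $\gamma_3$ are the two ends of one line, which forms a loop when closed at $v$. If this loop is contractible, or if $\gamma_1$ comes from the top, the $W_j$ are equal. Otherwise the loop winds above $z_1$, and $\gamma_1$ comes from the bottom, in some period $m$. In the second and third completions, the line from $z_j$ goes once around the cylinder, to the right and to the left respectively, before it follows $\gamma_1$. With $\phi=\chi+m\beta$, the weights are $2e^{i\phi}$, $e^{i(\phi+\beta)}$ and $e^{i(\phi-\beta)}$. Since $2+\tau e^{i\beta}+\tau^2e^{-i\beta}=0$, relation \eqref{triple} holds again.
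\end{proof}

\subsection{Continuity and boundary values}

\begin{lemma}\label{cont}
Fix $\eps$. Along a subsequence of meshes, $\Phi_\chi$ converges locally uniformly on $S\setminus(I+2\pi\Z)$ to a continuous function $\Phi^\eps_\chi$ that is holomorphic in the interior. On the top, $\Phi_\chi^\eps\in e^{-i\pi/6}\R$. On the bottom,
$$
\Phi_\chi^\eps(\theta)=e^{i\chi}\lim_{\delta\to0}\E^I[W_\chi(\theta)],\qquad0<\theta<2\pi-\eps .
$$
Moreover, $|\Phi^\eps_\chi(z)|\le C(\eps/d)^{1/3}$ whenever $d={\rm dist}(z,2\pi\Z)\ge4\eps$.
\end{lemma}

\begin{proof}
Let $|z-z'|\le s$. Couple $\P^z$ and $\P^{z'}$ by taking the symmetric difference with a short lattice path from $z$ to $z'$. By Lemma \ref{tail} and the Cauchy--Schwarz inequality, equicontinuity will follow if the two weights agree with high probability. Let $s\ll\rho\le\rho_0$.

Suppose first that $D(z,\rho)$ does not meet the boundary. The number of strands across $A(z;2s,\rho)$ is odd. If there is only one, the lines from $z$ and from $z'$ both leave along it. All other lines that meet $D(z,2s)$ are then contractible loops, and the two weights agree.

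If there are at least three strands, then for each strand $\gamma$ there is an arm, lying between two other strands, that avoids the hull of $\gamma$. Condition on the presence of a given $\gamma$. Off its hull, the configuration in the annulus is ordinary percolation, because the annulus has been cut open. So the arm has conditional probability at most $C(s/\rho)^\alpha$. The expected number of strands is bounded: cover the circle of radius $3\rho/4$ by small discs and use \eqref{strands}. Summing over $\gamma$, we see that the weights differ with probability at most $C(s/\rho)^\alpha$.

Suppose next that $z,z'\in D(x,s)$, where $x$ is a boundary point and $D(x,\rho)$ avoids $I$. By (i), with probability at least $1-C(s/\rho)^\alpha$ there is no strand across $A(x;2s,\rho)$. On this event the line from $z$ ends in $D(x,\rho)$. The other lines that meet $D(x,2s)$ have weight $1$, and the two weights agree. If $x$ is on the top, then $W\in e^{-i\pi/6}\R$. If $x=\theta\in(0,2\pi-\eps)$, couple $\P^z$ with $\P^I$ by a short path from $z$ to $\theta$. On the same event, $W=e^{i\chi}W_\chi(\theta)$.

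These two cases give asymptotic equicontinuity on compact sets, and they identify the boundary values. Lemma \ref{holo} says that the discrete integral of $\Phi_\chi$ around each triangle of the dual lattice vanishes. By Morera's theorem, every limit is holomorphic.

For the last assertion, put $d'=\min(d/2,\rho_0)$. If the cluster of the wired face stays in $D(0,d')$, its outer boundary is an arc that covers $I$ but not $z$, and so $W=0$. Hence $W\ne0$ requires an arm across $A(0;2\eps,d')$. This event is independent of $X$, and the bound follows from (ii) and Lemma \ref{tail}.
\end{proof}

\subsection{The boundary value problem}

\begin{proof}[Proof of Proposition \ref{limit}]
There are finitely many values of $\chi$ modulo $2\pi$. By a diagonal argument, Lemma \ref{cont} holds for all of them and for a sequence of values of $\eps$. Set
$$\Psi^\eps_\chi=\eps^{-1/3}e^{-i\chi}\,g\,\Phi_\chi^\eps.$$
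By \eqref{shift} and \eqref{gprop},
\begin{equation}\label{psishift}
\Psi^\eps_\chi(z+2\pi)=\Psi^\eps_{\chi+\beta}(z),\qquad\Psi^\eps_\chi(z+6\pi)=\Psi^\eps_\chi(z).
\end{equation}
By Lemma \ref{cont}, $\Psi^\eps_\chi$ is real on the bottom away from $I+2\pi\Z$, and $e^{i(\chi+x/6)}\Psi^\eps_\chi(x+iL)$ is real for all $x\in\R$. Also, $\Psi^\eps_\chi$ is bounded on $\{d\ge4\eps\}$, uniformly in $\eps$.

Extend these functions across both boundary lines by Schwarz reflection, and apply Montel's theorem as $\eps\to0$. A subsequential limit $\Psi_\chi$ is bounded near the points of $2\pi\Z$, so its singularities there are removable. It is thus holomorphic in a neighborhood of $S$ and has period $6\pi$. Write
$$\Psi_\chi(z)=\sum_{k\in\Z}b_k\,e^{ikz/3}.$$
Reality on the bottom gives $b_{-k}=\overline{b_k}$. The condition on the top gives
$$b_k\,r^{k/3}e^{i\chi}=\overline{b_{-k-1}}\;r^{-(k+1)/3}e^{-i\chi}.$$
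Hence $b_{k+1}=b_k\,r^{(2k+1)/3}e^{2i\chi}$, and so $b_k=b_0\,r^{k^2/3}e^{2ik\chi}$. In other words,
$$\Psi_\chi(z)=m_\chi\,\Theta(\chi+z/6),$$
where $m_\chi=b_0$ is real. By \eqref{psishift}, $m_{\chi+\beta}=m_\chi$. Finally, $\Psi_\chi=gF_\chi$ on $(0,2\pi)$.
\end{proof}

\section{The determination of the generating function}\label{S.det}

By Lemma \ref{tail}, we can fix a sequence of meshes along which $\E[2^\Lambda-1]$ converges to some $R$. Put
$$t=t(\chi)=u(\chi)^2-1=\frac{2\cos2\chi-1}{3}\,.$$
A winding loop forces $N=0$. So Theorem \ref{moments} and Lemma \ref{tail} give
\begin{equation}\label{Xi}
\Xi(\chi):=\lim_{\delta\to0}\E\bigl[2^\Lambda u(\chi)^{M}\bigr]=R+\sum_{n\ge0}\frac{f_n}{n!}\,t^n ,
\end{equation}
and the series is entire in $t$. Our aim is to show that $\Xi$ is a constant multiple of $\Theta$.

\subsection{Expansion near the wired face}

Fix $\chi_0$, and let $F_\chi$ be given by Proposition \ref{limit}. We compute its behavior as $\theta\to0$ directly from percolation.

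\begin{lemma}\label{first}
$\lim_{\theta\to0}\theta^{1/3}F_\chi(\theta)=c_0\,\Xi(\chi)$.
\end{lemma}

\begin{proof}
Let $\rho=\sqrt\theta$. Let $\ev L$ be the event that a black path in $D(0,\rho)$ joins $I$ to $[\theta,\rho]$. By (iii), $\Lim(\theta/\eps)^{1/3}\P^I[\ev L]=c_0$. On $\ev L$ the event $\ev E$ holds and $M_1=0$, so that $W_\chi(\theta)=2^\Lambda u(\chi)^M$.

On $\ev E\setminus\ev L$, the cluster $V$ reaches distance $\rho$. By duality, so does a white path from $(0,\theta)$. There is then one arm across $A(0;2\eps,\theta)$, and there are two arms of different colors across $A(0;2\theta,\rho)$. By (ii) and Lemma \ref{tail}, this event contributes $O((\eps/\theta)^{1/3}\sqrt\theta)$ to $\E^I[W_\chi(\theta)]$.

Now resample the colors in $D(0,\rho)$, without wiring. The new configuration has law $\P$ and is independent of $\ev L$. The numbers $M$ and $\Lambda$ are unchanged unless there is a strand across $A(0;2\rho,\rho_0)$. That event has probability $O(\rho^\alpha)$, and together with $X$ it is independent of $\ev L$. By the Cauchy--Schwarz inequality,
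$$
\E^I\bigl[2^\Lambda u(\chi)^M;\,\ev L\bigr]
=\P^I[\ev L]\,\Bigl(\E\bigl[2^\Lambda u(\chi)^M\bigr]+O(\rho^{\alpha/2})\Bigr).
$$
The lemma follows.
\end{proof}

\begin{lemma}\label{second}
There is a real number $\kappa$ such that for all $\chi\in\chi_0+\beta\Z$,
$$
\lim_{\theta\to0}\theta^{-2/3}\bigl(F_\chi(\theta)-F_{-\chi}(\theta)\bigr)
=\frac{c_0}{3}\bigl(\Xi'(\chi)+\kappa\,t'(\chi)\bigr).
$$
\end{lemma}

\begin{proof}
The limit on the left exists by Proposition \ref{limit} and Lemma \ref{first}, which gives $m_{-\chi}=m_\chi$. So we may compute it along any subsequence. We have
$$
W_\chi(\theta)-W_{-\chi}(\theta)=1_{\ev E}\,2^\Lambda\bigl(u(\chi+\beta)^{M_1}-u(\chi-\beta)^{M_1}\bigr)u(\chi)^{M_2},
$$
which vanishes if $M_1=0$. On $\ev E\cap\{M_1\ge2\}$ there is one arm across $A(0;2\eps,\theta)$, and there are three alternating arms across $A(0;2\theta,\rho_0)$. Any quantity bounded by $C\,2^X$ therefore has expectation $O(\eps^{1/3}\theta^{5/3})$ on this event.

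Suppose that $M_1=1$. Since $M$ is even, some crossing starts outside $(0,\theta)$, and so no arc can cover both $I$ and $\theta$. Thus $\ev E$ says that no arc covers $I$, which here is equivalent to the event $\ev A$ of Section \ref{s.wired}. On this event $\Lambda=0$ and $M_2=2N'+1$. Note also that $\ev A\subset\ev E\cap\{M_1\ge1\}$, and that
$$
\bigl(u(\chi+\beta)-u(\chi-\beta)\bigr)u(\chi)=-\frac{2}{\sqrt3}\sin2\chi=\frac{\sqrt3}{2}\,t'(\chi).
$$
Expanding $u(\chi)^{2N'}=(1+t)^{N'}$, we obtain
$$
\E^I\bigl[W_\chi(\theta)-W_{-\chi}(\theta)\bigr]
=\frac{\sqrt3}{2}\,t'(\chi)\sum_{n\ge0}\frac{t^n}{n!}\,\E^I\bigl[(N')_n;\,\ev A\bigr]+O(\eps^{1/3}\theta^{5/3}).
$$
Multiply by $\eps^{-1/3}\theta^{-2/3}$. By \eqref{Abound}, we can take the limit term by term. The terms with $n\ge1$ are given by Lemma \ref{palm}. The expectation in the term $n=0$ is bounded after this normalization, and it does not depend on $\chi$. Along a subsequence it converges to a number that we write as $\frac{2c_0}{3\sqrt3}(f_1+\kappa)$. The limit is then
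$$
\frac{c_0}{3}\,t'(\chi)\Bigl(\kappa+\sum_{n\ge0}\frac{f_{n+1}}{n!}\,t^n\Bigr),
$$
and we conclude with \eqref{Xi}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{cardy}}

Let $m=\Xi/\Theta$. This is a smooth even function on $\R$. Comparing Proposition \ref{limit} with Lemma \ref{first} shows that $m_\chi=c_0\,m(\chi)$. As $\chi_0$ is arbitrary, $m$ has period $\beta$.

Proposition \ref{limit} also gives
$$
\lim_{\theta\to0}\theta^{-2/3}\bigl(F_\chi(\theta)-F_{-\chi}(\theta)\bigr)=\frac{c_0}{3}\,m(\chi)\,\Theta'(\chi).
$$
By Lemma \ref{second}, $m\Theta'=(m\Theta)'+\kappa t'$ on $\chi_0+\beta\Z$. That is,
$$
m'(\chi)\,\Theta(\chi)=\tfrac43\,\kappa\sin2\chi\qquad\text{for }\chi\in\chi_0+\beta\Z .
$$
Add these equations for $\chi=\chi_0$, $\chi_0+\beta$ and $\chi_0+2\beta$. The right-hand sides cancel, while $m'$ takes the same value at the three points. Since $\Theta>0$, we get $m'(\chi_0)=0$. Hence $m$ is constant.

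Recall that $\cos2\chi=(1+3t)/2$. The identity $\Xi=m\Theta$ now reads
\begin{equation}\label{gen}
R+\sum_{n\ge0}\frac{f_n}{n!}\,t^n
=m\Bigl(1+2\sum_{k\ge1}r^{k^2/3}\,T_k\Bigl(\frac{1+3t}{2}\Bigr)\Bigr)
\end{equation}
for $t\in[-1,1/3]$. Both sides are entire, so it holds for all $t$. Differentiating at $t=0$ gives
\begin{equation}\label{fnformula}
f_n=2m\Bigl(\frac32\Bigr)^{n}\sum_{k\ge n}T_k^{(n)}(1/2)\,r^{k^2/3},\qquad n\ge1 .
\end{equation}

It remains to find $m$. Put $\eta=r^{1/12}\prod_{j\ge1}(1-r^{2j})$. In our notation, \cite[Theorem 1.2]{CFSX} states that
$$
p_1(r)=\frac{4L}{\sqrt3\,\pi\,\eta}\sum_{k\ge1}(-1)^{k-1}\,k\sin\Bigl(\frac{2\pi k}{3}\Bigr)\,r^{k^2/3}.
$$
We have $(-1)^{k-1}k\sin(2\pi k/3)=k\sin(\pi k/3)=\frac{\sqrt3}{2}T_k'(1/2)$. So by \eqref{fn},
$$
f_1=\frac{\sqrt3}{\eta}\sum_{k\ge1}T_k'(1/2)\,r^{k^2/3}.
$$
This is positive, and comparison with \eqref{fnformula} for $n=1$ gives $m=1/(\sqrt3\,\eta)$. Substituting this value in \eqref{fnformula} and using \eqref{fn} proves Theorem \ref{main}.

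By Theorem \ref{moments} and Lemma \ref{tail}, $\E[u^{2N}]$ converges to $\sum_nf_n(u^2-1)^n/n!$ as $\delta\to0$, locally uniformly in $u\in\mathbb C$. By \eqref{gen}, this limit differs by a constant from
$$
\frac{2}{\sqrt3\,\eta}\sum_{k\ge1}r^{k^2/3}\,T_{2k}\Bigl(\frac{\sqrt3\,u}{2}\Bigr).
$$
Taking the coefficient of $u^{2n}$ proves Theorem \ref{cardy}. \qed

\medbreak
\noindent{\bf Remark.}
The series in \eqref{fnformula} was obtained without using \cite{CFSX}, and for $n=1$ it is the series found there by a different method. The normalization can be checked in a second way. Evaluating the last display at $u=1$ and $u=0$ gives
$$
\lim_{\delta\to0}\P[N\ge1]=\frac{2}{\sqrt3\,\eta}\sum_{k\ge1}\Bigl(\cos\frac{\pi k}{3}-(-1)^k\Bigr)r^{k^2/3},
$$
which is the two-arm formula proved in \cite{SXZ}.

\end{document}
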